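\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Src}{\mathcal S}
\newcommand{\Rec}{\mathcal R}
\newcommand{\Tube}{\mathcal T}
\DeclareMathOperator{\supp}{supp}

\title{Uniqueness for an Inverse Obstacle Problem with a Subsonically Moving Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the wave equation outside an unknown obstacle that moves and deforms subsonically in a smooth, time-independent medium. Waves are generated in one open set and recorded in another. We prove that the data determine exactly the events lying on subsonic paths from the sources to the receivers, together with the type of the adjacent boundary condition. In particular, inaccessible boundary points are the only obstruction to uniqueness. If the two sets coincide and the motion is uniformly subsonic, we recover an isotropic sound speed along with the obstacle. No convexity, non-trapping or analyticity is assumed.
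\end{abstract}

\section{Introduction}

Let $n\ge2$. Let $\rho(x)>0$ and the positive definite matrix $A(x)$ be smooth on $\R^n$ and constant outside a compact set, and put
\[
P=\rho(x)\p_t^2-\nabla\cdot A(x)\nabla .
\]
Let $\Omega\subset\R\times\R^n$ be the part of spacetime that is not occupied by a moving obstacle, and consider the problem
\begin{equation}\label{PDE}
\begin{cases}
Pu=F&\text{in }\Omega,\\
Bu=0&\text{on }\p\Omega,\\
u=0&\text{for large negative }t,
\end{cases}
\end{equation}
where $B$ is the Dirichlet or the Neumann condition on each component of $\p\Omega$. We write $u=u^F$. For open sets $\Src,\Rec\subset\Omega$ of sources and receivers, the data are
\[
\Lambda F:=u^F|_{\Rec},\qquad F\in C_0^\infty(\Src),
\]
and we ask what they reveal about $\Omega$.

They need not reveal all of it. Stefanov \cite{St} found obstacles that move more slowly than sound but have boundary points which cannot exchange signals with the outside, however long one waits. The natural question is whether this is the only obstruction, that is, whether everything that can be reached and heard is determined. We show that it is, for every subsonic motion and every measurement interval.

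Our method comes from the work of de Hoop, Oksanen and Tittelfitz \cite{dHOT} on seismic ruptures. There the subsonic condition and finite speed of propagation isolate a region behind the first wave front. Time-sharp unique continuation identifies a layer of the unknown from this region, and the step is repeated. We peel in the same way, with a continuous family of subsonic curves in place of the layers.

The new difficulty is that the difference of two candidate waves is a solution only in $\Omega_1\cap\Omega_2$. Unique continuation along a curve needs a prolongation of that curve into the past, to a place where the difference is known to vanish. Each $\Omega_j$ admits such prolongations. Their intersection need not, since its channels can open and close. We therefore follow each curve back only as far as the first wave front, and prove that the competing obstacle cannot touch this part of the curve.

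\subsection{Previous literature}

For an obstacle at rest, uniqueness goes back to Schiffer \cite{LP}; see \cite{Is} for finite measurement times. Scattering by moving obstacles was developed by Cooper and Strauss, who recovered the convex hull of the obstacle \cite{CS}. Besides giving his counterexample, Stefanov \cite{St} proved uniqueness under additional assumptions on the motion. The closest work is that of Eskin and Ralston \cite{ER}. For a known medium, they give sufficient conditions under which Cauchy data on part of a fixed wall determine a moving boundary, and they study which boundary points are accessible along timelike curves. As far as we know, it has remained open whether accessibility itself suffices, and what is determined when it fails. Theorem \ref{th_obstacle} answers both questions. The related problem of a moving point source in an inhomogeneous medium is treated in \cite{QXZ}.

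When nothing moves, the sound speed is recovered by the boundary control method of Belishev \cite{B}, see also \cite{KKL,HLOS}. In coordinates that follow the obstacle, our coefficients depend on time in a merely smooth way. Uniqueness results for time-dependent coefficients typically assume analyticity in time \cite{E} or geometric conditions such as curvature bounds \cite{AFO}, and Theorem \ref{th_speed} needs neither. In that theorem we take $\Src=\Rec$; for unknown media and disjoint sets see \cite{Y}.

The analytic input is Tataru's theorem \cite{T}. Globalizing it by deformation of surfaces follows John \cite{J}, and the form used here is a relative of the timelike tube theorem \cite{Bo}. Lemma \ref{lem_BC} is a known form of the boundary control method, and we include its proof for completeness.

\section{Statement of the results}

The length of a velocity $v$ at $x$ is defined by $|v|_x^2=\rho(x)A(x)^{-1}v\cdot v$, so that sound has speed one. A \emph{curve} is a Lipschitz map $t\mapsto(t,x(t))$ on an interval, and we identify it with its image. Its \emph{speed} is the essential supremum of $|\dot x(t)|_{x(t)}$. A curve on a compact interval is \emph{subsonic} if its speed is less than one.

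We assume that $\Omega$ is the interior of a closed subset of $\R^{1+n}$ with smooth boundary, and that $\p\Omega\cap\{|t|\le T\}$ is compact for all $T$. We also assume that the normal $\nu=(\nu_t,\nu_x)$ satisfies
\begin{equation}\tag{SS}\label{SS}
\rho\,\nu_t^2<A\nu_x\cdot\nu_x\quad\text{on }\p\Omega .
\end{equation}
This says that the boundary moves more slowly than sound. We call such an $\Omega$, with a choice of $B$, a \emph{moving domain}. The Neumann condition is $\nu_x\cdot A\nabla u-\rho\nu_t\p_tu=0$. All functions are real unless stated otherwise.

For $F\in C_0^\infty(\Omega)$ the problem \eqref{PDE} has a unique solution $u^F\in C^\infty(\overline\Omega)$. It depends continuously on $F$ and has bounded support on bounded time intervals. This is the standard theory of mixed problems, applied in the coordinates of Section \ref{sec_curves}; see \cite[Section 24.1]{H} and \cite{Ik}.

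Let $I$ be an open interval, possibly $\R$. We require that $\Src$ and $\Rec$ are nonempty open subsets of $I\times\R^n$ with closures in $\Omega$, and that each of them satisfies
\begin{equation}\tag{T}\label{T}
\parbox{0.8\textwidth}{every point of the set lies on a smooth curve in the set that is defined on all of $I$ and is subsonic on compact subintervals.}
\end{equation}
Cylinders $I\times\omega$ satisfy \eqref{T}, and so do suitable neighborhoods of a subsonically moving instrument. The two sets may be disjoint.

\begin{definition}
We write $z\ll z'$ if a subsonic curve in $\Omega$ leads from $z$ to $z'$, and set
\[
\Omega^+=\{z\in\Omega;\ p\ll z\text{ for some }p\in\Src\},\qquad
\Omega^-=\{z\in\Omega;\ z\ll p\text{ for some }p\in\Rec\}.
\]
For $Q\subset\Omega$, let $\p_0Q$ consist of the points of $\p\Omega$ that have a neighborhood $N$ with $N\cap\Omega\subset Q$. The \emph{visible region} is $V=\Omega^+\cap\Omega^-$ and the \emph{visible boundary} is $\Sigma=\p_0V$.
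\end{definition}

We will see in Section \ref{sec_curves} that $\Sigma$ contains every boundary point that is accessible, meaning that it lies on a subsonic curve in $\overline\Omega$ from $\Src$ to $\Rec$. When two moving domains are compared, we attach the index $j=1,2$ to all associated objects, and $\Src,\Rec$ are the same for both. The first result is proved in Section \ref{sec_obstacle}.

\begin{theorem}\label{th_obstacle}
Let $\Omega_1$ and $\Omega_2$ be moving domains for the same operator $P$. Then $\Lambda_1=\Lambda_2$ if and only if $V_1=V_2$ and the boundary conditions have the same type on $\Sigma_1$. Moreover, $V_1=V_2$ implies that $\Sigma_1=\Sigma_2$ and that the two domains coincide near this set.
\end{theorem}

\begin{corollary}\label{cor_accessible}
In Theorem \ref{th_obstacle}, let $I=\R$, let $\Src$ and $\Rec$ be cylinders, and let $\Omega_1$ and $\Omega_2$ be connected. If every point of $\p\Omega_1$ is accessible and $\Lambda_1=\Lambda_2$, then $\Omega_1=\Omega_2$ and $B_1=B_2$.
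\end{corollary}

Next we let the medium be unknown as well. We take
\begin{equation}\label{iso}
P_j=c_j(x)^{-2}\p_t^2-\Delta,\qquad \Src=\Rec=I\times\omega,
\end{equation}
and $\Omega_j$ satisfies \eqref{SS} with respect to $P_j$. A \emph{loop} is a subsonic curve in $\Omega$ with both endpoints in $\Rec$. A \emph{homotopy} is a family of curves on a common compact interval that is continuous in the uniform norm and has speeds bounded by a common constant less than one. Let $D$ be the union of the loops that are joined, by a homotopy of loops, to a loop contained in $\Rec$. The next result is proved in Section \ref{sec_speed}.

\begin{theorem}\label{th_speed}
Assume \eqref{iso}. If $\Lambda_1=\Lambda_2$, then $D_1=D_2$ and $c_1=c_2$ on this set.
\end{theorem}

We have $D\subset V$. We do not know whether the speed is determined on $V\setminus D$, but this set is empty under a uniformity condition. Write $\Omega(t)=\{x;\ (t,x)\in\Omega\}$, and suppose that there are a connected open set $Y\subset\R^n$, a point $y_0\in Y$, constants $\kappa<1$ and $C$, and a smooth family of diffeomorphisms $\Phi_t:Y\to\Omega(t)$ such that
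\begin{equation}\tag{U}\label{U}
|\p_t\Phi_t|\le\kappa\, c\circ\Phi_t,\qquad |\p_y\Phi_t|\le C,\qquad \Phi_t(y_0)\in\omega,\qquad t\in\R .
\end{equation}

\begin{corollary}\label{cor_uniform}
Assume \eqref{iso} with $I=\R$. Suppose that $(\Omega_1,c_1)$ satisfies \eqref{U} and that $\Omega_2$ is connected. If $\Lambda_1=\Lambda_2$, then $\Omega_1=\Omega_2$, $B_1=B_2$, and $c_1=c_2$ on $\bigcup_t\Omega_1(t)$.
\end{corollary}

Neither corollary asks for accessibility or uniformity of the second domain. Section \ref{sec_examples} contains examples, including data on a fixed wall.

\section{The illuminated region}

The aim of this section is Lemma \ref{lem_light}, which identifies $\Omega^+$ in terms of the waves $u^F$.

\subsection{Subsonic curves}\label{sec_curves}

By \eqref{SS} and a partition of unity, there is a vector field $X=\p_t+b(t,x)\cdot\nabla$ on $\R^{1+n}$ that is tangent to $\p\Omega$ and has $|b|_x<1$. We take $b=0$ for large $|x|$, locally uniformly in $t$. We may also arrange that a given smooth subsonic curve in $\Omega$ is part of a flow line. The flow of $X$ gives \emph{co-moving coordinates} $(t,y)\in\R\times\overline{\Omega(0)}$ on $\overline\Omega$. On a bounded time interval, all curves with sufficiently small $|\dot y|$ are subsonic.

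Small perturbations of a subsonic curve in the Lipschitz norm are subsonic. Hence the relation $\ll$ is open, and it is clearly transitive. The sets $\Omega^\pm$ are open, $\Src\subset\Omega^+$, $\Rec\subset\Omega^-$, and
\begin{equation}\label{push}
z\in\Omega\cap\overline{\Omega^+}\ \text{ and }\ z\ll z'\quad\Longrightarrow\quad z'\in\Omega^+ .
\end{equation}
Using curves with small $|\dot y|$, we obtain the boundary version:
\begin{equation}\label{push2}
z\in\p\Omega\cap\overline{\Omega^+}\quad\Longrightarrow\quad\text{later points on the flow line of $z$ are in }\p_0\Omega^+ .
\end{equation}
The same holds for $\Omega^-$ with time reversed.

Suppose that a subsonic curve in $\overline\Omega$ leads from $\Src$ to $z\in\p\Omega$. Shift it slightly backward along $X$, and then push it into $\Omega$ by arbitrarily small inward flows. This shows that an earlier point on the flow line of $z$ is in $\overline{\Omega^+}$, so $z\in\p_0\Omega^+$. The same argument applies to $\Omega^-$. Thus accessible boundary points belong to $\Sigma$.

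\subsection{Finite speed of propagation}

An open set $Q\subset\Omega$ is a \emph{past set} if $z\ll z'$ and $z'\in Q$ imply $z\in Q$.

\begin{lemma}\label{lem_fsp}
Let $Q$ be a past set. Let $u\in C^\infty(Q)$ have all derivatives bounded on bounded sets, have bounded support on bounded time intervals, and vanish for $t\le T_0$. If $Pu=0$ in $Q$ and $Bu=0$ on $\p_0Q$, then $u=0$ in $Q$.
\end{lemma}

\begin{proof}
Fix $T>T_0$, and replace $Q$ by the past set of points of $\Omega$ that have $t<T$ and either lie in $Q$ or have $t<T_0$. In co-moving coordinates $Q=\{t<\theta(y)\}$ with $T_0\le\theta\le T$. The function $\theta$ is Lipschitz up to the boundary, because slow curves are subsonic. Put $\phi=\theta(y)-t$.

A subsonic curve cannot enter $Q$ as time increases. Therefore, for almost every $y$, we have $d\phi\le0$ on all vectors $\p_t+v\cdot\nabla$ with $|v|_x\le1$ at the point $(\theta(y),y)$. These vectors vary in a Lipschitz way along flow lines, so
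\begin{equation}\label{dphi}
d\phi(\p_t+v\cdot\nabla)\le C\phi,\qquad |v|_x\le1,
\end{equation}
almost everywhere in the part of $Q\cap\supp u$ where $t\ge T_0$.

Let $G=\operatorname{diag}(\rho,-A)$ and consider the energy current
\[
J=(J^0,J')=2(Xu)\,G\,du-G(du,du)\,X .
\]
Direct computation gives
\[
J^0\ge(1-|b|_x)(\rho u_t^2+A\nabla u\cdot\nabla u),\qquad
G^{-1}(J,J)=G^{-1}(X,X)\,G(du,du)^2\ge0 .
\]
The second inequality means that $|J'|_x\le J^0$. Since $Pu=0$, we also have $|\operatorname{div}J|\le CJ^0$. On $\p_0Q$ we have $\nu(J)=2(Xu)G(\nu,du)$, which vanishes under either boundary condition. By \eqref{dphi}, $\operatorname{div}(\phi J)\le C\phi J^0$. Hence $E(t)=\int\max(\phi,0)J^0\,dx$ satisfies $E'\le CE$ and $E(T_0)=0$. So $du=0$ in $Q$, and integration along flow lines gives $u=0$.
\end{proof}

\subsection{Unique continuation}

We use the following case of the main result of \cite{T}, which applies because the coefficients of $P$ do not depend on $t$.

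\begin{theorem}[Tataru]\label{th_T}
Let $\psi$ be smooth near $z$ and suppose that $\rho\psi_t^2<A\nabla\psi\cdot\nabla\psi$ at $z$. A smooth solution of $Pv=0$ near $z$ that vanishes where $\psi<\psi(z)$ vanishes in a neighborhood of $z$.
\end{theorem}

Given a smooth curve $\gamma(t)=(t,x(t))$ on $[t_0-\delta,t_0+\delta]$, define the tubes
\begin{equation}\label{tube}
\Tube_r=\{|t-t_0|<\delta,\ \psi_r<0\},\qquad
\psi_r(t,x)=|x-x(t)|_{x(t_0)}-r\Big(1-\frac{(t-t_0)^2}{\delta^2}\Big).
\end{equation}

\begin{lemma}\label{lem_tube}
Let $\kappa<1$. For every sufficiently small $\delta>0$ there is $r_0>0$ with the following property. Let $\gamma$ be as above with speed at most $\kappa$, and let $r\le r_0$. If a distribution $v$ solves $Pv=0$ near $\gamma\cup\Tube_r$ and vanishes near $\gamma$, then $v=0$ in $\Tube_r$.
\end{lemma}

\begin{proof}
In the tubes, the ratio of the norms $|\cdot|_x$ and $|\cdot|_{x(t_0)}$ is $1+O(\delta+r_0)$. Away from $\gamma$, the differential $d_x\psi_r$ has norm one with respect to the frozen norm, while $|\p_t\psi_r|\le\kappa+O(\delta)+2r/\delta$. So the hypothesis of Theorem \ref{th_T} holds there if $\delta$ and $r_0/\delta$ are small.

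Suppose first that $v$ is smooth. It vanishes in $\Tube_s$ for small $s$. If the supremum of such $s$ were less than $r$, the boundary of the corresponding tube would meet $\supp v$ at a point off $\gamma$. This contradicts Theorem \ref{th_T}.

In general we mollify $v$ in $t$, as in \cite{dHOT}. The result is a solution that is smooth in $t$, and hence smooth by elliptic regularity in $x$. We apply the smooth case in $\Tube_s$ for $s<r$ and pass to the limit.
\end{proof}

\begin{lemma}\label{lem_ucp}
Let $O\subset\R^{1+n}$ be open, and call $v\in\mathcal D'(O)$ a solution if $Pv=0$.
\begin{enumerate}
\item[(a)] Let the curves $\gamma_k\subset O$ have speed at most $\kappa<1$ and converge uniformly to $\gamma$ on an interval around $t_0$, and let $\gamma(t_0)\in O$. Then there is a neighborhood of $\gamma(t_0)$ in which every solution vanishes that vanishes near each $\gamma_k$.
\item[(b)] Let $\Gamma_s$, $s\in[0,1]$, be a homotopy in $O$. If a solution vanishes near $\Gamma_0$ and near the endpoints of all $\Gamma_s$, then it vanishes near every $\Gamma_s$.
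\end{enumerate}
\end{lemma}

\begin{proof}
For (a), replace $\gamma_k$, on a short interval around $t_0$, by a mollification of speed at most $(1+\kappa)/2$ near which the given solution still vanishes. Choose $\delta$ and $r_0$ small, independently of $k$ and of the solution. For large $k$ the tube $\Tube_{r_0}$ lies in $O$ and contains a fixed ball around $\gamma(t_0)$. Now apply Lemma \ref{lem_tube}.

For (b), the set of $s$ such that the solution vanishes near $\Gamma_s$ is open. It is closed by (a) and the assumption on the endpoints.
\end{proof}

\subsection{Waves in the illuminated region}

\begin{lemma}\label{lem_light}
Let $z\in\Omega$.
\begin{enumerate}
\item[(a)] If $z\notin\Omega^+$, then $u^F(z)=0$ for all $F\in C_0^\infty(\Src)$.
\item[(b)] If $z\in\Omega^+$ and its time $t_z$ is in $I$, then the map $F\mapsto(u^F(z),du^F(z))$ from $C_0^\infty(\Src)$ to $\R^{n+2}$ is onto.
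\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{push}, $Q=\Omega\setminus\overline{\Omega^+}$ is a past set, and every point of $\Omega\setminus\Omega^+$ is a limit of points of $Q$. So (a) follows from Lemma \ref{lem_fsp}.

For (b), let $\ell(u)=\alpha u(z)+\beta\cdot du(z)$ annihilate $u^F$ for all $F\in C_0^\infty(\Src)$. Define $v\in\mathcal D'(\Omega)$ by $\langle v,F\rangle=\ell(u^F)$. Since $u^{P\varphi}=\varphi$ for $\varphi\in C_0^\infty(\Omega)$, we have $Pv=\ell$. Moreover, $v=0$ in $\Src$ and in $\{t>t_z\}$.

Let $z'\in\Omega^+$ be close to $z$ but different from it, and let $\gamma$ be a subsonic curve in $\Omega$ from $p\in\Src$ to $z'$. Fix $t_1\in I$ later than both $z$ and $z'$. By \eqref{T} we may choose $X$ so that the flow line from $p$ stays in $\Src$ until time $t_1$. Let $\Gamma_s$ follow $\gamma$ until time $s$ and then a flow line until time $t_1$. This homotopy starts from a curve in $\Src$, ends with a curve through $z'$, and has all its endpoints outside $\supp v$.

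The homotopy may meet $z$. However, its $y$-coordinates fill a null set, because $n\ge2$. Therefore almost every small translation in $y$ moves it off $z$, and preserves the other properties. By Lemma \ref{lem_ucp}(b) in $O=\Omega\setminus\{z\}$, $v$ vanishes near the translated curves. Letting the translation tend to zero, we get from Lemma \ref{lem_ucp}(a) that $v=0$ near $z'$.

Thus $v$ is, near $z$, a finite combination of derivatives of $\delta_z$. If this combination were nonzero, $Pv$ would have order at least two. As $\ell$ has order at most one, we conclude that $\ell=0$.
\end{proof}

In the next lemma the two domains may carry different operators.

\begin{lemma}\label{lem_test}
Let $z$ have time in $I$.
\begin{enumerate}
\item[(a)] Let $z\in\Omega_1^+$ be a limit of points $z_k\in\Omega_1\cap\Omega_2$. If for every $F\in C_0^\infty(\Src)$ and every $k$ we have $u_1^F=u_2^F$ near $z_k$, then $z\in\Omega_2$.
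\item[(b)] Let $z\in\p_0\Omega_1^+$ have a neighborhood $N$ with $N\cap\Omega_1=N\cap\Omega_2$. If on this set $P_1=P_2$ and $u_1^F=u_2^F$ for all $F\in C_0^\infty(\Src)$, then $B_1$ and $B_2$ have the same type at $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $z\in\overline{\Omega_2}$, and by continuity $u_1^F$ and $u_2^F$ have the same value and differential at $z$. If $z\in\p\Omega_2$, then $B_2u_2^F(z)=0$ is a nontrivial linear relation among these. This contradicts Lemma \ref{lem_light}(b).

In (b), suppose that the types differ. Then $u_1^F$ has zero Cauchy data on $\p\Omega_1$ near $z$. Its extension by zero solves $P_1u=0$ in a fixed neighborhood of $z$, and it vanishes near the flow lines outside $\overline{\Omega_1}$. By Lemma \ref{lem_ucp}(a) it vanishes in a neighborhood of $z$ that does not depend on $F$. This again contradicts Lemma \ref{lem_light}(b).
\end{proof}

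\section{Recovery of the obstacle}\label{sec_obstacle}

In this section $P_1=P_2=P$. The following lemma carries out the peeling.

\begin{lemma}\label{lem_peel}
Suppose that $\Lambda_1=\Lambda_2$. Let $\gamma$ be a subsonic curve in $\Omega_1$ from a point of $\Omega_1^+$ to a point of $\Rec$. Then $\gamma\subset\Omega_2^+$, and $u_1^F=u_2^F$ near $\gamma$ for each $F\in C_0^\infty(\Src)$.
\end{lemma}

\begin{proof}
We may replace $\Src$ by $\Src\cap\{t>a\}$, where $a\in I$ is so early that $\gamma$ still starts in $\Omega_1^+$ and any one given $F$ is still admissible. Fix $a_0\in I$ with $a_0<a$.

The differences $w^F=u_1^F-u_2^F$ solve $Pw^F=0$ in $\Omega_1\cap\Omega_2$. Let $U$ be the largest open subset of $\Omega_1\cap\Omega_2$ in which all of them vanish. Then $\Rec\subset U$, and by Lemma \ref{lem_light},
\begin{equation}\label{same_light}
U\cap\Omega_1^+=U\cap\Omega_2^+\quad\text{at times in }I .
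\end{equation}
So it is enough to prove that $\gamma\subset U$.

Let $\gamma$ be defined on $[t_0,t_1]$. By \eqref{T}, choose the field $X_1$ for $\Omega_1$ so that the flow line through $\gamma(t_1)$ lies in $\Rec$ during $[a_0,t_1]$. For $s\in[t_0,t_1]$, let $\Gamma_s$ be the curve on $[a_0,t_1]$ that follows a flow line until it reaches $\gamma(s)$, and follows $\gamma$ afterwards. These curves form a homotopy in $\Omega_1$. Each of them enters $\Omega_1^+$ exactly once:
\[
\{t;\ \Gamma_s(t)\in\Omega_1^+\}=(\tau_s,t_1],\qquad a\le\tau_s<s .
\]
The time $\tau_s$ is continuous in $s$. Indeed, it is upper semicontinuous because $\Omega_1^+$ is open. If we had $s_k\to s$ and $\tau_{s_k}<t<\tau_s$, then $\Gamma_s(t)\in\overline{\Omega_1^+}$, and \eqref{push} would give $\Gamma_s(\tau_s)\in\Omega_1^+$, which is false.

Call $s$ \emph{good} if $\Gamma_s([\tau_s,t_1])\subset U$. The set of good $s$ is open and contains $t_1$. If it is also closed, then $t_0$ is good and the lemma follows. So let $s_k\to s$ with $s_k$ good, and abbreviate $\Gamma_k=\Gamma_{s_k}$, $\tau_k=\tau_{s_k}$, $\Gamma=\Gamma_s$ and $\tau=\tau_s$.

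\smallskip
\emph{Step 1: the second obstacle does not touch $\Gamma$ behind the front.}
For $t>\tau$, the point $\Gamma(t)\in\Omega_1^+$ is the limit of the points $\Gamma_k(t)$, which lie in $U$ for large $k$. By Lemma \ref{lem_test}(a), $\Gamma(t)\in\Omega_2$.

\smallskip
\emph{Step 2: it does not touch $\Gamma$ at the front.}
The point $z=\Gamma(\tau)$ lies in $\Omega_1\cap\overline{\Omega_2}$. Suppose that $z\in\p\Omega_2$. Near $z$, choose coordinates $(t,y)$ in which $z=(\tau,0)$, $\Omega_2=\{y_n>0\}$, and the lines $y=\text{const}$ are subsonic.

Choose $\kappa<1$ larger than the speeds of these lines near $z$ and of all $\Gamma_k$. Let $K$ be the convex set of velocities $\dot y$ that have speed at most $\kappa'$ at $z$, where $\kappa<\kappa'<1$. Fix a small convex coordinate neighborhood $N\subset\Omega_1$ of $z$. In $N$, all velocities in $K$ are uniformly subsonic. Also $0$ and the velocities of the $\Gamma_k$ lie in a fixed compact convex subset of the interior of $K$.

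Take $\delta>0$ so small that $\Gamma([\tau,\tau+\delta])\subset N$. The velocity of the chord from $z$ to $\Gamma(\tau+\delta)$ is an average of velocities of $\Gamma$, so it is interior to $K$. For $0<\delta'<\delta$, let $\sigma_k$ be the following broken line. It starts at $\Gamma_k(\tau_k)$, keeps $y$ constant until it reaches a point $z_k'$ at time $\tau+\delta'$, and then goes straight to $\Gamma_k(\tau+\delta)$. If $\delta'$ is small and $k$ is large, its velocities are in $K$.

The convex combinations of $\Gamma_k|_{[\tau_k,\tau+\delta]}$ and $\sigma_k$ form a homotopy in $N\cap\Omega_2$ with fixed endpoints, and its first curve lies in $U$. By Lemma \ref{lem_ucp}(b), each $w^F$ vanishes near $z_k'$. The points $z_k'$ converge to $z'=(\tau+\delta',0)\in\p\Omega_2$. On the other hand, $z\in\overline{\Omega_1^+}$ and $z\ll z'$ in $\Omega_1$, so $z'\in\Omega_1^+$ by \eqref{push}. This contradicts Lemma \ref{lem_test}(a). Hence $z\in\Omega_2$.

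\smallskip
\emph{Step 3: unique continuation.}
By Step 2 there is $\delta>0$ such that $\Gamma_k([\tau_k-\delta,\tau_k])\subset\Omega_1\cap\Omega_2$ for large $k$. The point $\Gamma_k(\tau_k)$ is in $U$ and not in $\Omega_1^+$, so by \eqref{same_light} it is not in $\Omega_2^+$ either. By \eqref{push}, the points $\Gamma_k(t)$ with $\tau_k-\delta\le t<\tau_k$ lie outside the closures of both $\Omega_1^+$ and $\Omega_2^+$. Both waves vanish near these points by Lemma \ref{lem_light}(a). Therefore
\[
\Gamma_k([\tau_k-\delta,t_1])\subset U .
\]
Steps 1 and 2 allow us to apply Lemma \ref{lem_ucp}(a), with $O=\Omega_1\cap\Omega_2$, at every time in $[\tau,t_1)$. It gives $\Gamma([\tau,t_1))\subset U$. Finally $\Gamma(t_1)\in\Rec\subset U$, so $s$ is good.
\end{proof}

\begin{lemma}\label{lem_boundary}
If $V_1=V_2$, then $\Omega_1$ and $\Omega_2$ coincide near every point of $\Sigma_1$, and $\Sigma_1=\Sigma_2$.
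\end{lemma}

\begin{proof}
Let $z\in\Sigma_1$. Then $z\in\overline{V_2}\subset\overline{\Omega_2}$. Suppose that $z\in\Omega_2$. The points just before and just after $z$ on the flow line of $X_1$ are in $\Omega_2\cap\overline{V_2}$. By \eqref{push} and its time reversal, $z\in V_2=V_1\subset\Omega_1$, which is false.

So the relatively open set $\Sigma_1\subset\p\Omega_1$ is contained in $\p\Omega_2$. The two smooth boundaries therefore coincide near $\Sigma_1$, and the domains lie on the same side because both contain $V_1$. The last claim follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_obstacle}]
Suppose that $\Lambda_1=\Lambda_2$. Each $z\in V_1$ is the initial point of a curve $\gamma$ as in Lemma \ref{lem_peel}. As $\gamma\subset\Omega_2^+$ and $\gamma$ ends in $\Rec$, we have $z\in V_2$. By symmetry $V_1=V_2$, and $u_1^F=u_2^F$ on this set. Lemmas \ref{lem_boundary} and \ref{lem_test}(b) give the assertions about the boundary.

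Conversely, suppose that $V_1=V_2=V$ and that the boundary conditions agree on $\Sigma_1$. Let $F\in C_0^\infty(\Src)$, and define $\tilde u$ on $\Omega_1^-$ by $\tilde u=u_2^F$ in $V$ and $\tilde u=0$ elsewhere.

We claim that $\tilde u=u_2^F$ near each $z\in\Omega_1^-\cap\p V$. By \eqref{push}, every point reached from $z$ by a sufficiently short subsonic curve lies in $V\subset\Omega_2$. Hence $z\notin\p\Omega_2$, since otherwise the flow line of $X_2$ would be such a curve. Thus $z\in\Omega_2$, and then $z\in\Omega_2^-$. Near $z$ we therefore have $V=\Omega_2^+$, and the claim follows from Lemma \ref{lem_light}(a).

It follows that $\tilde u$ is smooth and that all its derivatives are bounded on bounded sets. Since $\supp F\cap\Omega_1^-\subset V$, it solves $P\tilde u=F$ in $\Omega_1^-$. The condition $B_1\tilde u=0$ holds on $\Sigma_1$ by Lemma \ref{lem_boundary} and the assumption, and it holds trivially off $\overline V$. By \eqref{push2} these two sets together are dense in $\p_0\Omega_1^-$, so the condition holds on all of $\p_0\Omega_1^-$.

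Lemma \ref{lem_fsp} in the past set $\Omega_1^-$ now gives $u_1^F=\tilde u$. On $\Rec\cap V$ this is $u_1^F=u_2^F$. On $\Rec\setminus V$ both waves vanish by Lemma \ref{lem_light}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_accessible}]
We have $\Sigma_1=\p\Omega_1$. Starting from $z\in\Omega_1$, move backward in time at speed $1/2$ along a path in $\R^n$ that ends in the base of the cylinder $\Src$. Either this curve reaches $\Src$ within $\Omega_1$, or it meets $\p\Omega_1$ and passes through $V_1$ just before doing so. In both cases $z\in\Omega_1^+$. Similarly $z\in\Omega_1^-$, so $V_1=\Omega_1$. By Theorem \ref{th_obstacle}, $\Omega_1\subset\Omega_2$ and $\p\Omega_1\subset\p\Omega_2$, with the same boundary conditions. As $\Omega_2$ is connected, the domains are equal.
\end{proof}

\section{Recovery of the sound speed}\label{sec_speed}

We now assume \eqref{iso}, and write $\rho_j=c_j^{-2}$. Let $d_j$ be the distance of the metric $c_j^{-2}dx^2$.

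\subsection{A local step without obstacles}

The lemma below combines the boundary control method \cite{B} with products of harmonic functions, as in \cite{PBK}. It uses approximate controllability, a standard consequence of Theorem \ref{th_T}, see \cite{KKL,HLOS}. Namely, in the absence of obstacles, for a ball $E\subset\R^n$ and $\eta>0$, the functions $u_j^F(\eta,\cdot)$ with $F\in C_0^\infty((0,\eta)\times E)$ form a dense subspace of $L^2(M_j)$, where $M_j=\{x;\ d_j(x,E)<\eta\}$.

\begin{lemma}\label{lem_BC}
Let $\Omega_1=\Omega_2=\R^{1+n}$. If $u_1^F=u_2^F$ in $(0,2\eta)\times E$ for all $F\in C_0^\infty((0,\eta)\times E)$, then $c_1=c_2$ in $M_1$.
\end{lemma}

\begin{proof}
For two such sources $F$ and $H$, put $W_j(t,s)=\int u_j^F(t)u_j^H(s)\rho_j\,dx$. This function vanishes if $t\le0$ or $s\le0$, and it satisfies the Blagoveshchenskii identity
\[
(\p_t^2-\p_s^2)W_j=\int\big(F(t)u_j^H(s)-u_j^F(t)H(s)\big)\,dx .
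\]
The right side does not depend on $j$ for $t,s<2\eta$, so $W_1(\eta,\eta)=W_2(\eta,\eta)$. Hence $u_1^F(\eta)\mapsto u_2^F(\eta)$ extends to a unitary map from $L^2(M_1,\rho_1dx)$ onto $L^2(M_2,\rho_2dx)$.

If $\varphi$ is harmonic in $\R^n$, then $\p_t^2\int u_j^F\varphi\rho_j\,dx=\int F\varphi\,dx$. Thus $\int u_j^F(\eta)\varphi\rho_j\,dx$ does not depend on $j$, and the unitary map sends $\varphi|_{M_1}$ to $\varphi|_{M_2}$. It follows that
\[
\int_{M_1}\varphi\varphi'\rho_1\,dx=\int_{M_2}\varphi\varphi'\rho_2\,dx
\]
for all harmonic $\varphi,\varphi'$, and by bilinearity also for complex ones. Following Calder\'on \cite{C}, take $\varphi=e^{(i\xi+\zeta)\cdot x}$ and $\varphi'=e^{(i\xi-\zeta)\cdot x}$ with $\zeta\perp\xi$ and $|\zeta|=|\xi|$. We find that $1_{M_1}\rho_1$ and $1_{M_2}\rho_2$ have the same Fourier transform.
\end{proof}

\subsection{Peeling along loops}

\begin{proof}[Proof of Theorem \ref{th_speed}]
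Taking $F=P_1\varphi$ with $\varphi\in C_0^\infty(\Rec)$, we get $u_2^F=u_1^F=\varphi$ in $\Rec$, so $(P_1-P_2)\varphi=0$. Hence $c_1=c_2$ in $\omega$, and the open set
\[
O=\{(t,x)\in\Omega_1\cap\Omega_2;\ x\notin\supp(c_1-c_2)\}
\]
contains $\Rec$. Consider all smooth solutions of $P_1v=0$ in $O$ that vanish in $\Rec$, and let $U\supset\Rec$ be the largest open subset of $O$ in which they all vanish.

We first move the sources and receivers into $U$. We claim that
\begin{equation}\label{transfer}
u_1^F=u_2^F\ \text{ in }U\qquad\text{for all }F\in C_0^\infty(U).
\end{equation}
For $F\in C_0^\infty(\Rec)$ this follows from the definition of $U$. Let $v_j^H$ solve $P_jv=H$ in $\Omega_j$ and $B_jv=0$, and vanish for large positive $t$. Green's formula gives $\int u_j^FH=\int Fv_j^H$. Therefore, if $H\in C_0^\infty(U)$, the solution $v_1^H-v_2^H$ vanishes in $\Rec$, and hence in $U$. Green's formula, used once more, gives \eqref{transfer}.

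Let $\Gamma_s$ be a homotopy of loops for the first medium, with $\Gamma_0\subset\Rec$. The set of $s$ with $\Gamma_s\subset U$ is open and contains $0$. To see that it is closed, let loops $\Gamma_k\subset U$ of the homotopy converge to $\Gamma$. The endpoints of $\Gamma$ are in $\Rec\subset U$. Let $t_0$ be an interior time. The point $\Gamma(t_0)$ is in $\Omega_1^+$, so it is in $\Omega_2$ by Lemma \ref{lem_test}(a).

We show next that $\Gamma(t_0)\in O$. Mollify $\Gamma_k$ near $t_0$, keeping it inside $U$, and form the tubes \eqref{tube} around it. Choose $\delta$ and $r_0$ as in Lemma \ref{lem_tube}, small and independent of $k$. Then fix $k$ so large that
\[
\Gamma(t_0)\in\Tube_{r_0},\qquad \overline{\Tube_{r_0}}\subset\Omega_1\cap\Omega_2 .
\]
Let $r>0$ be the largest number not exceeding $r_0$ with $\Tube_r\subset O$. By Lemma \ref{lem_tube}, $\Tube_r\subset U$.

Suppose that $r<r_0$. Then $\p\Tube_r$ contains a point $(t^*,x^*)$ with $x^*\in\supp(c_1-c_2)$. This point is off the axis, so $\psi_r$ is smooth near it. Because the speeds do not depend on time, the whole line $x=x^*$ avoids $\Tube_r$. Hence $\p_t\psi_r(t^*,x^*)=0$. Choose a vector $e$ with $d_x\psi_r(t^*,x^*)e=1$. Taylor's formula gives
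\[
\psi_r(t^*+s,x^*-\varepsilon e)\le-\varepsilon+C(\varepsilon^2+s^2).
\]
Put $\eta=\varepsilon^{2/3}$. For small $\varepsilon$ there is thus a small ball $E$ around $x^*-\varepsilon e$ such that
\[
(t^*-\eta,t^*+\eta)\times E\subset\Tube_r\subset U,\qquad d_1(x^*,E)<\eta .
\]
Moreover, waves generated in this cylinder reach neither obstacle before time $t^*+\eta$. Until then they agree with the waves in $\R^{1+n}$. By \eqref{transfer} and Lemma \ref{lem_BC}, $c_1=c_2$ near $x^*$, which is a contradiction. Therefore $r=r_0$ and $\Gamma(t_0)\in O$.

Now Lemma \ref{lem_ucp}(a) gives $\Gamma(t_0)\in U$. Thus $\Gamma\subset U$, and all loops of the homotopy lie in $U$. In particular they form a homotopy of loops for the second medium. So $D_1\subset D_2$ and $c_1=c_2$ on $D_1$. The reverse inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_uniform}]
Let $z=(t_0,\Phi_{t_0}(y))\in\Omega_1$, and let $\sigma:[0,L]\to Y$ be a path from $y_0$ to $y$ of unit Euclidean speed. For small $\varepsilon>0$, \eqref{U} shows that
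\[
\Gamma_s(t)=\Big(t,\Phi_t\big(\sigma(\max\{sL-\varepsilon|t-t_0|,0\})\big)\Big),\qquad |t-t_0|\le L/\varepsilon,\quad s\in[0,1],
\]
is a homotopy of loops. We have $\Gamma_0\subset\Rec$ and $z\in\Gamma_1$, so $D_1=\Omega_1$. By Theorem \ref{th_speed} and its proof, $\Omega_1\subset\Omega_2^+$, and in $\Omega_1$ we have $c_1=c_2$ and $u_1^F=u_2^F$ for all $F\in C_0^\infty(\Rec)$.

Suppose that $z\in\p\Omega_1\cap\Omega_2$. The flow line of $X_1$ through $z$ lies in $\overline{\Omega_1}\subset\overline{\Omega_2^+}$. It is subsonic for $c_2$, since $c_1=c_2$ on $\overline{\Omega_1}$. By \eqref{push}, $z\in\Omega_2^+$. Lemma \ref{lem_test}(a), with the indices exchanged, gives $z\in\Omega_1$, which is false. Hence $\Omega_1$ is open and closed in $\Omega_2$, and the domains are equal. Lemma \ref{lem_test}(b) gives $B_1=B_2$.
\end{proof}

\section{Examples}\label{sec_examples}

The first two examples concern \eqref{iso} with $I=\R$. In both, Corollary \ref{cor_uniform} determines the motion, the boundary condition and the sound speed, which may have trapped rays and conjugate points.

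\begin{example}
Suppose that $\Omega(t)$ is connected, and that the obstacle is at rest for $t\le-T_0$ and for $t\ge T_0$. Then \eqref{U} holds, whatever the subsonic deformation in between.
\end{example}

\begin{proof}
Pick $y_0\in\omega$. We can choose $X$ so that $b$ has compact support in $\R^{1+n}$ and vanishes on $\R\times\{y_0\}$. Its flow satisfies \eqref{U}.
\end{proof}

\begin{example}
Let $K$ be a smooth compact body with connected complement, and let $\Omega(t)=\R^n\setminus(K+a(t))$. If $\sup|\dot a|<\min c$ and $\sup|a|<\operatorname{dist}(K,\omega)$, then \eqref{U} holds.
\end{example}

\begin{proof}
Choose $\chi\in C_0^\infty(\R^n;[0,1])$ with $\chi=1$ near $K$, $\chi=0$ on $\omega$, and $\sup|\nabla\chi|\,\sup|a|<1$. Then $\Phi_t(y)=y+\chi(y)a(t)$ is a diffeomorphism of $\R^n$ that maps $K$ onto $K+a(t)$, and it satisfies \eqref{U}.
\end{proof}

The last example covers measurements on a wall, as in \cite{ER}.

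\begin{example}
Let $\Omega_1,\Omega_2\subset\R\times M$, where $M$ is a bounded smooth domain and $\R\times\p M$ is a Dirichlet part of both boundaries. Let $P_1=P_2$, and let $\Gamma\subset\p M$ be open and nonempty. Suppose that the Dirichlet-to-Neumann maps, with data supported and observed in $I\times\Gamma$, coincide. Then Theorem \ref{th_obstacle} applies after $M$ is enlarged across $\Gamma$, with $\Src=\Rec=I\times\omega$ for any ball $\omega$ compactly contained in the added part.
\end{example}

\begin{proof}
Enlarge $M$ to a smooth domain by modifying its boundary only within a compact subset of $\Gamma$, and keep the Dirichlet condition. For $F\in C_0^\infty(I\times\omega)$, let $u_1^F$ be the wave in the first enlarged domain. Solve the equation in $\Omega_2$ with the same Dirichlet data on $\R\times\p M$. By the assumption and causality, the Neumann data agree on $I\times\Gamma$. Hence this solution and the restriction of $u_1^F$ to the added part fit together into a solution in the second enlarged domain, for times in $I$. By uniqueness it equals $u_2^F$, so $\Lambda_1=\Lambda_2$.
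\end{proof}

\end{document}
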